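\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\m}{\mathfrak m}
\newcommand{\dist}{\mathsf d}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Ph}{\mathsf P}
\newcommand{\cV}{\mathcal V}
\newcommand{\bRic}{\mathbf{Ric}}
\newcommand{\tn}[1]{\|#1\|_{\mathrm{tr}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Jac}{Jac}
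\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Exc}{Exc}

\title[Volume rigidity for maps from $\RCD$ spaces]{Volume rigidity for maps from $\RCD$ spaces to nonpositively curved Einstein manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We establish the sharp lower bound for the volume of a compact noncollapsed $\RCD$ space that dominates a closed Einstein manifold of nonpositive curvature. For locally symmetric targets of any rank without hyperbolic plane factors, equality holds only for Riemannian coverings. Consequently, a manifold with a lower Ricci bound, bounded diameter and almost minimal volume is diffeomorphic to a covering of the target. These results extend the real hyperbolic theory of Besson, Courtois and Gallot. We replace the Dirichlet energy by the integral of the trace norm of the differential. An almost superharmonic weight makes a minimizer Lipschitz, and a blow-up argument bounds its Jacobian almost everywhere.
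\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

A lower Ricci bound on the source and nonpositive curvature of the target produce well-controlled maps in every homotopy class. For manifolds, this is the theorem of Eells--Sampson \cite{ES}. For $\RCD(K,N)$ sources and $\CAT(0)$ targets, Lipschitz estimates and Bochner inequalities were obtained by Gigli \cite{Gigli23} and Mondino--Semola \cite{MS} for harmonic maps, and by Han--Zhang--Zhu \cite{HZZ} for the heat flow. These estimates use only the sign of the target curvature. Rigidity theory requires a sharp comparison between the sizes of the two curvatures, together with its equality case.

The model result is due to Besson--Courtois--Gallot \cite{BCG95,BCG99}. If a closed $n$-manifold with $\Ric\ge-(n-1)$, $n\ge3$, maps with degree $d\ge1$ to a hyperbolic manifold $Y$, then its volume is at least $d\Vol(Y)$. Equality holds only for Riemannian coverings. Bessi\`eres--Besson--Courtois--Gallot \cite{BBCG} proved a corresponding stability theorem. Storm \cite{Storm} treated Alexandrov sources. Connell--Dai--N\'u\~nez-Zimbr\'on--Perales--Su\'arez-Serrato--Wei \cite{CDNPSW} treated noncollapsed $\RCD$ sources, and theirs is the earlier work closest to this paper.

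All these proofs pass through the volume entropy. Bishop's bound for the entropy is attained only in constant curvature, so they do not give the sharp constant for any other Einstein target. In higher rank the entropy inequality is itself a difficulty: see \cite{CF1,Merlin} for products of rank one spaces and \cite{CF2} for nonsharp bounds. Under a scalar curvature bound, the sharp volume inequality on hyperbolic manifolds was conjectured by Schoen \cite{Schoen}. In dimension three it follows from Perelman's work, and LeBrun \cite{LeBrun} proved an analogue for complex hyperbolic surfaces. A bound for the simplicial volume with a dimensional constant is announced in \cite{OAI}.

This paper gives the sharp inequality for noncollapsed $\RCD$ sources and all nonpositively curved Einstein targets. It also gives rigidity and stability in every rank. The entropy plays no role in the proof.

\subsection{Main results}

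Throughout, $n\ge2$ and $(X,\dist,\m)$ is a compact $\RCD(K,n)$ space with $\m=\mathcal H^n$. It may have boundary and need not be orientable. The target $(Y,g_Y)$ is a closed connected smooth $n$-manifold of nonpositive sectional curvature, and $f:X\to Y$ is continuous.

For a Lipschitz map $v:X\to Y$, let $\lambda_1,\dots,\lambda_n$ be the singular values of $\dd v$. Put $\tn{\dd v}:=\sum_i\lambda_i$ and $\Jac v:=\prod_i\lambda_i$, and define
\[
 \cV(f):=\inf\Big\{\int_X\Jac v\,\dd\m:\ v\text{ is Lipschitz and homotopic to }f\Big\}.
\]
By the area formula, $\cV(f)\ge|\deg f|\Vol(Y)$ when $X$ and $Y$ are closed oriented manifolds. For general $X$, one has $\cV(f)\ge\Vol(Y)$ whenever all maps homotopic to $f$ are onto, for example when $f$ is a homotopy equivalence.

For an orthonormal basis $(e_i)$ of $T_yY$, set $k_{ij}:=-\sec(e_i,e_j)\ge0$ and $k_{ii}:=0$. Suppose that $\Ric_Y=-g_Y$, so that $\sum_jk_{ij}=1$. If a symmetric endomorphism $h$ of $T_yY$ has eigenbasis $(e_i)$ and eigenvalues $h_i$, put
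\begin{equation}\label{eq:Q}
 Q_y(h):=|h|^2+\sum_{i,j}k_{ij}h_ih_j=\frac12\sum_{i,j}k_{ij}(h_i+h_j)^2 .
\end{equation}
This quadratic form appears in Koiso's work on Einstein deformations \cite{Koiso}. We call $Y$ \emph{nondegenerate} if $Q_y$ is positive definite for at least one $y$. By Lemma~\ref{lem:nondeg}, this holds in both of the following cases:
\begin{itemize}
\item $Y$ is locally symmetric and its universal cover has no factor $\mathbb H^2$;
\item $n\ge3$ and all sectional curvatures are negative at some point.
\end{itemize}

Finally, $\Scal$ denotes the trace of the absolutely continuous part of the Ricci measure of $X$; see Definition~\ref{def:scal}. It satisfies $\Scal\ge nK$. We write $\Scal_-:=\max\{-\Scal,0\}$.

\begin{theorem}[Volume comparison and rigidity]\label{thm:main}
Assume that $\Ric_Y=-g_Y$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has
\begin{equation}\label{eq:main}
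 \cV(f)\le\int_X\Big(\frac{\Scal_-}{n}\Big)^{n/2}\dd\m .
\end{equation}
In particular, $\mathcal H^n(X)\ge\cV(f)$ if $K=-1$.
\item Let $K=-1$ and let $Y$ be nondegenerate. Then $\mathcal H^n(X)=\cV(f)$ if and only if $X$ is a smooth manifold and $f$ is homotopic to a Riemannian covering.
\end{enumerate}
\end{theorem}

Products of hyperbolic surfaces have nontrivial Einstein deformations, so (ii) needs a hypothesis on $Y$. For a smooth source and a hyperbolic target, \eqref{eq:main} specializes to the inequality proposed in \cite{Schoen}. Since (ii) applies to singular limits, it has the following consequence for smooth manifolds.

\begin{corollary}[Differentiable rigidity]\label{cor:stab}
Let $Y$ be oriented and nondegenerate, with $\Ric_Y=-g_Y$. For all $D,\varepsilon>0$ and every integer $d\ge1$ there is $\delta>0$ with the following property. Suppose that a closed connected oriented $n$-manifold $(M,g)$ admits a map of degree $d$ to $Y$, and that
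\[
 \Ric_M\ge-g,\qquad \operatorname{diam}M\le D,\qquad \Vol(M)\le d\Vol(Y)+\delta .
\]
Then $M$ is diffeomorphic, and $\varepsilon$-close in the Gromov--Hausdorff distance, to a $d$-sheeted Riemannian covering of $Y$.
\end{corollary}

Both results rest on a pointwise estimate, for which $Y$ need not be Einstein.

\begin{theorem}[Schwarz lemma on $\RCD$ spaces]\label{thm:schwarz}
For every $c>0$ there is a Lipschitz map $u$ homotopic to $f$ such that
\begin{equation}\label{eq:schwarz}
 \sum_{i,j}k_{ij}\lambda_i\lambda_j\le-\Scal+2c\qquad\m\text{-a.e. on }\{\Jac u>0\}.
\end{equation}
Here $k_{ij}$ is computed in an orthonormal basis in which $\dd u\,\dd u^*=\operatorname{diag}(\lambda_i^2)$.
\end{theorem}

We do not treat collapsed sources or singular targets, and we make no claim about minimal entropy in higher rank.

\subsection{New ingredients}

We minimize $\int a\tn{\dd u}\,\dd\m$ for a weight $a>0$. On surfaces, the unweighted functional is essentially that of Trapani--Valli \cite{TV}. Suppose for a moment that everything is smooth and that $\dd u$ is invertible, with polar decomposition $RS$. The Euler--Lagrange equation is $\dv(aR)=0$, and a second divergence gives
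\[
 \sum_{i,j}k_{ij}\lambda_i\lambda_j+\sum_{i,j}\langle\nabla_iR_j,\nabla_jR_i\rangle
 =-\Scal+\frac{2\Delta a}{a}-\frac{|\nabla a|^2}{a^2}.
\]
For constant $a$, an identity of this type is known as the scalar constraint of massive gravity \cite{DMZ}. The right side is the negative of Perelman's weighted scalar curvature \cite{Perelman}. The second sum turns out to be nonnegative because $S$ is positive. This computation is only a guide, and the proof needs three further ingredients.

\smallskip\noindent\emph{Choice of the weight.}
Minimizers of an energy with linear growth can jump, and their Jacobians can concentrate. We find a weight with $\Delta a\le ca$ that admits a Lipschitz minimizer. The fixed point argument is modelled on the Gale--Nikaid\^o--Debreu lemma \cite{Debreu}.

\smallskip\noindent\emph{A blow-up in place of the Bochner formula.}
Neither the map nor the metric can be differentiated twice. Near a typical point of full rank, however, $u$ is close to a gradient. We vary $u$ with a cutoff built from its potential, so that the variation is again almost a gradient. The source then enters only through its scalar curvature.

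\smallskip\noindent\emph{Exclusion of concentration.}
In the equality case the minimizers become isometric in measure as $c\to0$, but their Lipschitz bounds are lost. We compute how much energy one barycentric smoothing step removes. This bounds the Dirichlet energy of the limit by the sharp constant.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} lists the facts about $\RCD$ spaces that we use. Section~\ref{sec:weight} constructs the weight and the minimizer. Section~\ref{sec:charts} prepares the coordinates for the blow-up, and Section~\ref{sec:schwarz} proves Theorem~\ref{thm:schwarz}. Theorem~\ref{thm:main} and Corollary~\ref{cor:stab} are proved in Section~\ref{sec:rigidity}.

\section{Preliminaries}\label{sec:prelim}

Put $\kappa:=\max\{-K,0\}$. Metric balls are written $B_r$, and Euclidean balls about the origin are written $D_r$. For matrices, $A:B=\tr(A^TB)$, and $A^{\mathrm a}$ is the antisymmetric part of $A$. Repeated Greek indices are summed.

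\subsection{Noncollapsed $\RCD$ spaces}

The space $X$ is geodesic and Ahlfors $n$-regular. It supports a $(1,1)$-Poincar\'e inequality and has the Sobolev-to-Lipschitz property. It is $n$-rectifiable, its tangent module has dimension $n$, and the area formula holds; see \cite{DPG} and \cite[Section~2]{CDNPSW}. The group $\pi_1(X)$ is finitely generated, and $X$ has a simply connected cover $\tilde X$, which is again $\RCD(K,n)$ \cite{MW,Wang}. We also use the following three facts.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F:reif} Almost every $x_0\in X$ has tangent cone $\R^n$. At such a point, the intrinsic Reifenberg theorem gives continuous maps $\Psi_r:\overline D_r\to X$ with $\dist(\Psi_r(0),x_0)=o(r)$ that change distances by $o(r)$ as $r\to0$. See \cite[Appendix~1]{CC} and \cite{DPG,KM}.
\item\label{F:stab} Along a pointed measured Gromov--Hausdorff convergent sequence of $\RCD(K,n)$ spaces, a convergent sequence of functions with uniformly bounded gradients and Laplacians converges strongly in $W^{1,2}_{\rm loc}$. Its Laplacians converge weakly \cite{AH1,AH2}.
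\item\label{F:split} On an $\RCD(0,n)$ space, $n$ harmonic functions with orthonormal gradients define an isometry onto $\R^n$ \cite[Lemma~1.21]{ABS}.
\end{enumerate}

\subsection{The heat kernel and the trace norm}

Let $\Ph_t$ and $p_t$ denote the heat semigroup and the heat kernel of $X$ or of $\tilde X$. By \cite{JLZ}, for $0<t\le1$,
\begin{equation}\label{eq:gauss}
 C^{-1}t^{-n/2}e^{-C\dist^2/t}\le p_t,\qquad
 p_t+\sqrt t\,|\nabla p_t|\le Ct^{-n/2}e^{-\dist^2/(Ct)} .
\end{equation}
On $X$, the kernel $p_t$ converges uniformly to $1/\m(X)$ as $t\to\infty$.

\begin{lemma}[Gradient estimate for the trace norm]\label{lem:BE}
Let $\Phi\in W^{1,2}_{\rm loc}(\tilde X,\R^n)$, and assume that its Sobolev norms on unit balls grow at most polynomially. Then $\tn{\dd\Ph_s\Phi}\le e^{\kappa s}\Ph_s\tn{\dd\Phi}$ almost everywhere, for $0<s\le1$.
\end{lemma}

\begin{proof}
The heat flow $\mathsf H_s$ on $1$-forms satisfies $\mathsf H_s\dd=\dd\Ph_s$ \cite{Gigli18}. Braun \cite{Braun} proved that $|\mathsf H_s\omega|\le e^{\kappa s}\Ph_s|\omega|$ for every square integrable $1$-form $\omega$. Let $\Phi\in W^{1,2}$. Take a measurable singular value decomposition of $\dd\Phi$, and approximate its singular vectors in $\R^n$ by simple functions. This exhibits $\dd\Phi$ as an $L^2$-limit of finite sums $\sum_l\omega_l\otimes e_l$, where the $e_l$ are constant unit vectors and $\sum_l|\omega_l|=\tn{\dd\Phi}$. Apply Braun's inequality to each $\omega_l$ and pass to the limit. The general case follows by cutting off $\Phi$ and using \eqref{eq:gauss}.
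\end{proof}

\subsection{Test functions and scalar curvature}

A \emph{test function} is a Lipschitz function $w$ with $\Delta w\in W^{1,2}\cap L^\infty$. We use the calculus of \cite{Savare,Gigli18}. Test functions are dense in $W^{1,2}$, are stable under smooth composition, and have Hessians in $L^2$. The expression
\[
 \bRic(w,w):=\tfrac12\boldsymbol\Delta|\nabla w|^2-\big(\langle\nabla w,\nabla\Delta w\rangle+|\Hess w|^2\big)\m
\]
is a finite measure, bounded below by $K|\nabla w|^2\m$. For $z=\Phi(w_1,\dots,w_n)$ with $\Phi$ smooth, the chain rules for $\Gamma_2$ and for the Hessian give
\begin{equation}\label{eq:ricchain}
 \bRic(z,z)=\sum_{i,j}\partial_i\Phi(w)\,\partial_j\Phi(w)\,\bRic(w_i,w_j).
\end{equation}
Since $X$ is noncollapsed, $\tr\Hess w=\Delta w$ \cite{Han,DPG}.

\begin{definition}\label{def:scal}
Let $w$ be an $n$-tuple of test functions, with Gram matrix $G_w:=(\langle\nabla w_i,\nabla w_j\rangle)$. On $\{\det G_w>0\}$ set
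\[
 \Scal_w:=\sum_{i,j}(G_w^{-1})_{ij}\frac{\dd\bRic(w_i,w_j)}{\dd\m}\ \ge\ nK,
\]
and set $\Scal_w:=-\infty$ elsewhere. Then $\Scal$ is the essential supremum of the functions $\Scal_w$.
\end{definition}

Countably many sets $\{\det G_w>0\}$ cover almost all of $X$, so $\Scal\ge nK$. On a smooth manifold, $\Scal$ is the usual scalar curvature.

\section{Weighted minimizers of the trace-norm energy}\label{sec:weight}

We first smooth maps by taking barycenters with respect to the heat kernel, a device that goes back to Jost \cite{Jost} and Sturm \cite{Sturm}. The resulting estimate is then used to choose the weight.

\subsection{Barycentric smoothing}

Let $\tilde Y$ be the universal cover of $Y$. The maps $\log_y:\tilde Y\to T_y\tilde Y$ are $1$-Lipschitz. The Hessian $H_y(q)$ of $\frac12\dist^2(\cdot,q)$ at $y$ satisfies $I\le H_y(q)\le C(1+\dist(y,q))I$.

A continuous map is homotopic to $f$ exactly when it has an $f_*$-equivariant lift $\tilde X\to\tilde Y$. We use the same letter for a map and for this lift. An equivariant map $v$ is \emph{Sobolev} if $\varphi\circ v\in W^{1,2}_{\rm loc}(\tilde X)$ for every Lipschitz function $\varphi$ on $\tilde Y$. For such $v$ and $0<s\le1$, let $v_s(x)$ be the barycenter of $\nu_x:=v_*(p_s(x,\cdot)\m)$. Put
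\[
 \bar H_x:=\int H_{v_s(x)}(q)\,\dd\nu_x(q)\ \ge\ I .
\]

\begin{lemma}[Smoothing estimate]\label{lem:smooth}
The map $v_s$ is Lipschitz and equivariant, and for almost every $x$,
\begin{equation}\label{eq:smooth}
 \tn{\dd v_s}(x)\le e^{\kappa s}\int_{\tilde X}\tn{\bar H_x^{-1}\circ D\log_{v_s(x)}\circ\,\dd v(x')}\;p_s(x,x')\,\dd\m(x').
\end{equation}
In particular, $\tn{\dd v_s}\le e^{\kappa s}\Ph_s\tn{\dd v}$.
\end{lemma}

\begin{proof}
The point $v_s(x)$ is the unique zero of $\Xi(x,y):=\Ph_s(\log_y\circ\,v)(x)$, and $\nabla_y\Xi\le-I$. By \eqref{eq:gauss}, both $\Xi$ and $\nabla_y\Xi$ are continuous, and they are locally Lipschitz in $x$, locally uniformly in $y$. Hence $v_s$ is Lipschitz.

Fix $x_0$ and put $y_0:=v_s(x_0)$. Expanding the identity $\Xi(x,v_s(x))=0$ in the second variable shows that the Lipschitz constant of
\[
 x\longmapsto\log_{y_0}v_s(x)-\bar H_{x_0}^{-1}\Xi(x,y_0)
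\]
on $B_\rho(x_0)$ tends to zero with $\rho$. Apply Lemma~\ref{lem:BE} to $\Phi=\bar H_{x_0}^{-1}\log_{y_0}\circ\,v$. Since $\Ph_s\tn{\dd\Phi}$ is continuous, we obtain \eqref{eq:smooth} at every Lebesgue point $x_0$ of $\tn{\dd v_s}$.
\end{proof}

\subsection{The choice of the weight}

Fix $c>0$. For a measure $\mu\ge0$ with $\mu(X)=\m(X)$, define
\begin{equation}\label{eq:weight}
 a[\mu]:=c\int_0^\infty e^{-ct}\Ph_t\mu\,\dd t .
\end{equation}
This function has mean one, and it has a positive lower bound independent of $\mu$.

\begin{proposition}[Lipschitz minimizers]\label{prop:exist}
There are such a measure $\mu$ and a Lipschitz map $u$ that minimizes $\int a[\mu]\tn{\dd v}\,\dd\m$ among all Lipschitz maps $v$ homotopic to $f$.
\end{proposition}

\begin{proof}
Consider the finite measures $g\m$ such that $g\ge\tn{\dd v}$ for some Lipschitz map $v\simeq f$, and let $\mathcal C$ be the weak closure of this family. It contains $L_0\m$ for some constant $L_0$. The geodesic interpolation $(p,q)\mapsto(1-t)p+tq$ in $\tilde Y$ is $(1-t)$-Lipschitz in $p$ and $t$-Lipschitz in $q$, so $\mathcal C$ is convex. By Lemma~\ref{lem:smooth}, $\mathcal C$ is invariant under $\nu\mapsto e^{\kappa s}(\Ph_s\nu)\m$.

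Let $\varphi\ge0$ be continuous with mean one. Put $a=a[\varphi\m]$, and let $\nu$ minimize $\int a\,\dd\nu$ over $\mathcal C$. Then $\int a\,\dd\nu\le e^{\kappa s}\int\Ph_sa\,\dd\nu$. Moreover, $(\Ph_sa-a)/s\to c(a-\varphi)$ uniformly as $s\to0$. Therefore
\begin{equation}\label{eq:walras}
 \int\varphi\,\dd\nu\le\Big(1+\frac\kappa c\Big)\int a\,\dd\nu\le L\,\m(X),\qquad L:=\Big(1+\frac\kappa c\Big)L_0 .
\end{equation}

Let $\varphi_1,\varphi_2,\dots$ be uniformly dense among such functions $\varphi$, and fix $k$. For $t$ in the standard simplex of $\R^k$, let $\mathcal Z(t)$ be the set of vectors $(\int\varphi_i\,\dd\nu)_{i\le k}$, where $\nu$ ranges over the minimizers for $\varphi=\sum t_i\varphi_i$. These sets are nonempty, convex and contained in a fixed cube, and $\mathcal Z$ has closed graph. Kakutani's theorem gives a fixed point of
\[
 (t,y)\longmapsto\Big(\operatorname*{arg\,max}_{t'}\,t'\cdot y\Big)\times\mathcal Z(t).
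\]
At this point, $\max_iy_i=t\cdot y\le L\m(X)$ by \eqref{eq:walras}. We have thus found a measure $\mu_k$, and a minimizer $\nu_k$ for $a_k:=a[\mu_k]$, such that $\int\varphi_i\,\dd\nu_k\le L\int\varphi_i\,\dd\m$ for all $i\le k$.

Along a subsequence, $\mu_k\rightharpoonup\mu$ and $\nu_k\rightharpoonup\nu\in\mathcal C$, and then $\nu\le L\m$. For each $t_0>0$, the part of the integral \eqref{eq:weight} over $t\ge t_0$ converges uniformly as $k\to\infty$. The remainder is nonnegative and has mass at most $ct_0\m(X)$. Hence $a_k\to a:=a[\mu]$ in $L^1$, and $\int a\,\dd\nu\le\liminf_k\int a_k\,\dd\nu_k$. It follows that
\begin{equation}\label{eq:numin}
 \int a\,\dd\nu\le\int a\tn{\dd v}\,\dd\m\qquad\text{for every Lipschitz }v\simeq f .
\end{equation}

Choose maps $v^j$ and functions $g_j\ge\tn{\dd v^j}$ with $g_j\m\rightharpoonup\nu$. For fixed $s$, the functions $\Ph_sg_j$ converge uniformly to $\Ph_s\nu\le L$. By Lemma~\ref{lem:smooth}, there is therefore a Lipschitz map $u^s\simeq f$ with $\tn{\dd u^s}\le e^{\kappa s}\Ph_s\nu+s$. These maps are uniformly Lipschitz, so they subconverge uniformly to a map $u\simeq f$ as $s\to0$. After an isometric embedding of $Y$ in Euclidean space, their differentials converge weakly. Convexity of the trace norm gives $\int a\tn{\dd u}\,\dd\m\le\int a\,\dd\nu$, and \eqref{eq:numin} completes the proof.
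\end{proof}

\section{Coordinates and weights at almost every point}\label{sec:charts}

This section provides a substitute for normal coordinates and a Lipschitz approximation of the weight. The errors have relative size $o(r^2)$ on balls of radius $r$, which is the accuracy needed to detect curvature. We fix an $n$-tuple $w$ of test functions.

\subsection{Almost normal coordinates}

\begin{lemma}[Second-order charts]\label{lem:chart}
For almost every $x_0\in\{\det G_w>0\}$ there is an $n$-tuple $z$ of quadratic polynomials in $w$, with $z(x_0)=0$, that has the following properties as $r\to0$. Here $G:=G_z$ and $B_r:=B_r(x_0)$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\fint_{B_r}|\Hess z|^2\,\dd\m=o(1)$ and $\fint_{B_r}|G-I|^2\,\dd\m=o(r^2)$.
\item $|\bRic(z_\alpha,z_\alpha)-\Scal_w(x_0)\m|(B_r)=o(r^n)$.
\item On $B_{4r}$ the map $z$ changes distances by $o(r)$.
\item There is a Borel set $\Omega_r\subset B_{4r}$ on which $|z(x)-z(x')|\ge\frac12\dist(x,x')$, on which $|G-I|\le\frac12$ almost everywhere, and for which
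\[
 \m(B_{4r}\setminus\Omega_r)+|D_{3r}\setminus z(\Omega_r)|=o(r^{n+2}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $H^\alpha_{\beta\gamma}:=\Hess w_\alpha(\nabla w_\beta,\nabla w_\gamma)$. Choose $x_0$ as in \ref{F:reif}. Require it also to be an $L^2$-Lebesgue point of $G_w$, of $H^\alpha_{\beta\gamma}$ and of $|\Hess w|$, and a Lebesgue point of the measures $\bRic(w_i,w_j)$. After an affine change of $w$, which does not affect $\Scal_w$, we have $w(x_0)=0$ and $G_w(x_0)=I$. Set
\[
 z_\alpha:=w_\alpha-\tfrac12H^\alpha_{\beta\gamma}(x_0)w_\beta w_\gamma .
\]
The chain rule for the Hessian gives the first estimate in (a). Since $|\nabla G|\le C|\Hess z|$ and $G$ has Lebesgue value $I$ at $x_0$, the Poincar\'e inequality on dyadic balls gives the second. Item (b) follows from \eqref{eq:ricchain}.

We claim that for every $\sigma>0$ there is $\delta\in(0,\frac14)$ with the following property. If $\rho\le\delta^2$ and $\fint_{B_t(x)}|G-I|^2\le\delta$ for all $t\le\rho/\delta$, then $z$ changes distances on $B_\rho(x)$ by at most $\sigma\rho$. Otherwise, take counterexamples with $\delta\to0$ and rescale them by $1/\rho$. By \ref{F:stab}, the limit is an $\RCD(0,n)$ space carrying $n$ harmonic functions with orthonormal gradients that do not define an isometry. This contradicts \ref{F:split}. The claim and (a) give (c).

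Now take $\sigma=\frac14$. Let $\Omega_r$ consist of the points $x\in B_{4r}$ with $\fint_{B_t(x)}|G-I|^2\le\delta$ for all $t\le16r/\delta$. The two pointwise bounds in (d) follow from the claim with $\rho=2\dist(x,x')$ and from Lebesgue differentiation. The weak maximal inequality and (a) give $\m(B_{4r}\setminus\Omega_r)=o(r^{n+2})$. By (c) and \ref{F:reif}, the continuous map $z\circ\Psi_{7r/2}$ is within $o(r)$ of an orthogonal map. By degree theory, $z(B_{4r})\supset D_{3r}$. Thus $D_{3r}\setminus z(\Omega_r)$ lies in the Lipschitz image of $B_{4r}\setminus\Omega_r$, which proves (d).
\end{proof}

To this chart we attach the vector fields
\[
 E_\alpha:=\nabla z_\alpha-\tfrac12(G-I)_{\alpha\beta}\nabla z_\beta,\qquad
 \Theta:=\Delta z_\alpha\nabla z_\alpha-\tfrac12\nabla\tr G .
\]
Let $(\bar E_\alpha)$ be a measurable orthonormal frame equal to $(G^{-1/2})_{\alpha\beta}\nabla z_\beta$ where $|G-I|\le\frac12$. Then $|\bar E_\alpha-E_\alpha|\le C|G-I|^2$ and $|\Theta|\le C|\Hess z|$. The identity $\tr\Hess=\Delta$ gives
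\begin{align*}
 \langle\nabla G_{\alpha\beta},\nabla z_\beta\rangle
 &=\Hess z_\alpha(\nabla z_\beta,\nabla z_\beta)+\Hess z_\beta(\nabla z_\alpha,\nabla z_\beta)\\
 &=\Delta z_\alpha+\tfrac12\langle\nabla\tr G,\nabla z_\alpha\rangle+O(|G-I||\Hess z|).
\end{align*}
From this and the definition of $\bRic$ we obtain
\begin{align}
 \dv E_\alpha&=\tfrac12\langle\Theta,\nabla z_\alpha\rangle+O(|G-I||\Hess z|),\label{eq:divE}\\
 \dv\Theta&=\big(|\Delta z|^2-|\Hess z|^2\big)\m-\bRic(z_\alpha,z_\alpha).\label{eq:divTheta}
\end{align}

\subsection{Approximation of the weight}

\begin{lemma}[Regularized weights]\label{lem:weight}
Let $a=a[\mu]$. For almost every $x_0$ as in Lemma~\ref{lem:chart} and all small $r$, there are Lipschitz functions $a_r>0$ with $\Delta a_r\le ca_r$ such that
\[
 \fint_{B_{4r}}|a-a_r|\,\dd\m=o(r^2),\qquad \sup_{B_{4r}}|\nabla a_r|\le C,\qquad C^{-1}\le a_r(x_0)\le C .
\]
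Moreover, each $\langle\nabla a_r,\nabla z_\alpha\rangle$ converges to a constant in mean square over $B_{4r}$.
\end{lemma}

\begin{proof}
For almost every $x_0$ there is a number $\mu_0\ge0$ such that $\mu':=\mu-\mu_0\m$ satisfies $|\mu'|(B_r)=o(r^n)$. Put
\[
 a_r:=\mu_0(1-e^{-cr^2})+c\int_{r^2}^\infty e^{-ct}\Ph_t\mu\,\dd t .
\]
Integration by parts in $t$ gives $\Delta a_r\le ca_r$. By \eqref{eq:gauss}, $\fint_{B_{4r}}\Ph_t|\mu'|=o(1)$ uniformly for $t\le r^2$, which proves the first estimate. Also by \eqref{eq:gauss}, $\Ph_t\mu+\sqrt t|\nabla\Ph_t\mu|\le C$ on $B_{4r}$ for $r^2\le t\le1$. This proves the other two estimates. It also shows that $|\nabla(a_r-a_\rho)|\le C\rho$ on $B_{4r}$ for $r<\rho\le1$.

The gradients $\nabla a_{1/k}$ do not depend on $x_0$. We may therefore require $x_0$ to be a Lebesgue point of all the functions $\langle\nabla a_{1/k},\nabla w_i\rangle$. The last assertion follows by letting first $r\to0$ and then $k\to\infty$.
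\end{proof}

\section{The Schwarz lemma}\label{sec:schwarz}

We now show that the minimizer of Proposition~\ref{prop:exist} satisfies \eqref{eq:schwarz}. The blow-up limit is a field of infinitesimal rotations solving a linear system, and we treat this system first.

\subsection{The excess and the linearized inequality}

For an $n\times n$ matrix $F$, put $W(F):=\tn F-\tr F\ge0$. This function is convex and positively homogeneous, hence subadditive. If $F=RS$ is a polar decomposition, then
\begin{equation}\label{eq:W1}
 W(F)=\tfrac12(R-I)^T(R-I):S,\qquad |F^{\mathrm a}|^2\le|F-S|^2\le2|F|\,W(F).
\end{equation}
Near a positive definite symmetric matrix $P$, the function $W$ is smooth and has gradient $R-I$. For all matrices $F$ and vectors $p,q$ we have
\begin{equation}\label{eq:W2}
 W(F)\le C_P|F-P|^2,\qquad W(p\otimes q)=|p||q|-p\cdot q\le\tfrac12|p-q|^2 .
\end{equation}

\begin{lemma}[Positivity]\label{lem:linear}
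Let $\lambda_1,\dots,\lambda_n>0$, and let $A\in L^2(D_1)$ take values in antisymmetric matrices. Assume that the vector $(\partial_\beta A_{\alpha\beta})_\alpha$ is constant and that the $2$-form with components $(\lambda_j+\lambda_k)A_{jk}$ is closed. If $\bar\eta$ is a positive multiple of $(1-|x|^2)_+^4$, then
\[
 \int_{D_1}D^2\bar\eta:A^TA\,\dd x\ge0,
\]
with equality only if $A$ is constant.
\end{lemma}

\begin{proof}
Suppose first that $A$ is smooth on $\overline D_1$, and put $\omega_{ijk}:=\partial_iA_{jk}$. Two integrations by parts show that the integral equals $\int\bar\eta\,(\mathcal T+|\dv A|^2)\,\dd x$, where $\mathcal T:=\sum_{i,j,k}\omega_{ijk}\omega_{kji}$.

The terms of $\mathcal T$ with a repeated index add up to $\sum_{i,j}\omega_{iji}^2$. Three distinct indices, say $1,2,3$, contribute $-2(t_1t_2+t_2t_3+t_3t_1)$, where $(t_1,t_2,t_3):=(\omega_{123},\omega_{231},\omega_{312})$. Closedness says that
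\[
 \lambda_1(t_2+t_3)+\lambda_2(t_3+t_1)+\lambda_3(t_1+t_2)=0 .
\]
If $t\ne0$, two of the three brackets must have strictly opposite signs, say the first two. Then
\[
 t_1t_2+t_2t_3+t_3t_1=(t_2+t_3)(t_3+t_1)-t_3^2<0 .
\]
Consequently $\mathcal T\ge c_\lambda|DA|^2$ for some $c_\lambda>0$.

Dilation and mollification preserve the hypotheses. By approximation, the integral in the statement is at least $c_\lambda\int\bar\eta|DA|^2\,\dd x$ for every admissible $A\in L^2$.
\end{proof}

\subsection{The blow-up argument}

\begin{proof}[Proof of Theorem~\ref{thm:schwarz}]
Let $a$ and $u$ be given by Proposition~\ref{prop:exist}. An essential supremum is attained along a countable family. It therefore suffices to fix $w$ and to prove \eqref{eq:schwarz} with $\Scal_w$ in place of $\Scal$, almost everywhere on $\{\det G_w>0,\ \Jac u>0\}$.

Let $x_0$ be a point of this set to which Lemmas~\ref{lem:chart} and~\ref{lem:weight} apply, and which is a Lebesgue point of each $\dd u(\nabla w_i)$. Write $U$ for $u$ in normal coordinates at $u(x_0)$. After orthogonal changes of $U$ and $z$, the Lebesgue value of $(\langle\nabla U_\alpha,\nabla z_\beta\rangle)$ at $x_0$ is $S_0=\operatorname{diag}(\lambda_i)>0$. We must show that
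\begin{equation}\label{eq:Lambda}
 \Lambda:=c-\tfrac12\Scal_w(x_0)-\tfrac12\sum_{i,j}k_{ij}\lambda_i\lambda_j\ \ge\ 0 .
\end{equation}
Let $T(y)$ be the positive square root of the matrix of $g_Y$, and put $F:=T(U)\,(\dd U_\alpha(\bar E_\beta))$. Then $\tn{\dd u}=\tn F$.

\smallskip\noindent\emph{Step 1: choice of scales.}
Define
\[
 \Exc(r):=r^2+\min_{O\in \mathrm O(n)}\fint_{B_r}\big(\tn F-O:F\big)\,\dd\m .
\]
This tends to zero with $r$. Since $\Exc(r)\ge r^2$, there is a sequence $r\to0$ along which
\begin{equation}\label{eq:doubling}
 \Exc(r/2)\ge8^{-3}\varepsilon^2,\qquad\text{where }\varepsilon^2:=\Exc(4r).
\end{equation}
All limits below are taken along subsequences of this sequence. We may assume that $r/\varepsilon\to\tau\ge0$.

The optimal matrix $O$ on $B_{4r}$ is the polar factor of the mean of $F$, so it tends to $I$. For each $r$, rotate the normal coordinates so that it equals $I$. Then divide $\dist$, $z$ and $U$ by $r$, divide $\m$ by $r^n$, and keep the same notation. On $B_4$ we now have
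\begin{equation}\label{eq:small}
 \int W(F)\,\dd\m\le C\varepsilon^2,\qquad \|G-I\|_{L^2}+\|\Hess z\|_{L^2}=o(r).
\end{equation}
The matrices $F$ are uniformly bounded and converge to $S_0$ in measure. By the Poincar\'e inequality and the Lipschitz bound, $U-S_0z\to0$ uniformly. In the rescaled coordinates,
\begin{equation}\label{eq:T}
 T(y)=I+r^2T_0(y)+o(r^2)\ \text{ in }C^1_{\rm loc},\qquad
 T_0(y)_{\alpha\beta}=-\tfrac16\langle R^Y(e_\alpha,y)y,e_\beta\rangle .
\end{equation}
Finally, $\hat a:=a_r/a_r(x_0)$ satisfies, for some constant vector $\ell$,
\begin{equation}\label{eq:ahat}
 |\hat a-1|+|\nabla\hat a|\le Cr,\qquad \Delta\hat a\le cr^2\hat a,\qquad
 \|\langle\nabla\hat a,\nabla z_\alpha\rangle-r\ell_\alpha\|_{L^2}=o(r).
\end{equation}

\smallskip\noindent\emph{Step 2: compactness.}
Let $\Omega\subset B_4$ be the set from Lemma~\ref{lem:chart}(d), and identify it with $z(\Omega)\subset\R^n$. Its complements in $B_4$ and in $D_3$ have measure $o(r^2)$. On $\Omega$ we have $\m=(\det G)^{-1/2}\dd x$. This density is bounded above and below, and it tends to $1$ in measure. It therefore affects none of the limits or lower semicontinuity statements below.

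Extend $U|_\Omega$ to a uniformly Lipschitz map $\bar U$ on $\R^n$, and put $Z:=(\dd z_\alpha(\bar E_\beta))$. Then $|Z-I|\le C|G-I|$, and $F=T(U)\,D\bar U\,Z$ almost everywhere on $\Omega$. By \eqref{eq:W1} and \eqref{eq:small},
\[
 \|F-D\bar U\|_{L^2(\Omega)}=o(r),\qquad\|(D\bar U)^{\mathrm a}\|_{L^2(D_2)}\le C\varepsilon .
\]
On $D_2$ take the Helmholtz decomposition
\[
 \bar U=\nabla\phi+b,\qquad \dv b=0,\qquad b\text{ tangent to }\partial D_2,\qquad\phi(0)=0 .
\]
Gaffney's inequality on the ball \cite{Schwarz} gives $\|b\|_{W^{1,q}}\le C_q\|(D\bar U)^{\mathrm a}\|_{L^q}$ for $2\le q<\infty$. Taking $q>n$, we see that $b\to0$ uniformly, so $\phi\to\frac12S_0x\cdot x$ in $C^1$. Taking $q=2$, we may assume that $b/\varepsilon\to\bar b$ weakly in $W^{1,2}(D_2)$ and strongly in $L^2(D_2)$.

Choose sets $\Omega'\subset\Omega$, with $\m(\Omega\setminus\Omega')\to0$, on which $F\to S_0$ uniformly. Write $F=RS$ on $\Omega'$, and put $A:=\mathbf 1_{\Omega'}(R-I)/\varepsilon$. By \eqref{eq:W1}, $A$ is bounded in $L^2$, so we may assume that $A\rightharpoonup\bar A$. The identity
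\begin{equation}\label{eq:symA}
 A+A^T=-\varepsilon A^TA
\end{equation}
shows that $\bar A$ is antisymmetric. The matrices $F^{\mathrm a}/\varepsilon$ are bounded in $L^2$, and they equal $(AS)^{\mathrm a}$ on $\Omega'$. Hence
\begin{equation}\label{eq:curl}
 F^{\mathrm a}/\varepsilon\rightharpoonup(D\bar b)^{\mathrm a}=(\bar AS_0)^{\mathrm a}\quad\text{in }L^2(D_2).
\end{equation}
In particular, the $2$-form with components $(\lambda_j+\lambda_k)\bar A_{jk}$ is closed. By \eqref{eq:W1} and lower semicontinuity, there is a measure $\mathfrak e\ge0$ on $D_2$ such that
\begin{equation}\label{eq:defect}
 \varepsilon^{-2}W(F)\,\m|_\Omega\rightharpoonup\tfrac12\bar A^T\bar A:S_0\,\dd x+\mathfrak e .
\end{equation}

\smallskip\noindent\emph{Step 3: the variation.}
Fix $0<\delta<\frac12\min_i\lambda_i$, let $\chi(t):=t_+^4$, and put
\[
 \psi:=\tfrac12S_0x\cdot x+\delta(1-|x|^2),\qquad h:=\psi-\phi,\qquad\eta:=\chi(h),\qquad\zeta:=\chi'(h).
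\]
The functions $h,\eta,\zeta$ converge in $C^1$ to $\bar h=\delta(1-|x|^2)$, $\bar\eta=\chi(\bar h)$ and $\bar\zeta=\chi'(\bar h)$. For small $r$, both $\eta$ and $\zeta$ are supported in $D_{3/2}$. Given $V\in C^\infty_c(D_1,\R^n)$, define on $B_4$
\[
 \xi:=\zeta(z)\big(\nabla\psi(z)-U\big)+\varepsilon V(z).
\]
These fields are uniformly Lipschitz and supported in $B_2$. They are almost gradients:
\begin{equation}\label{eq:xi}
 \xi=(\nabla\eta)(z)+\varepsilon\xi_1,\qquad \xi_1=V-\zeta b/\varepsilon\ \text{ on }\Omega,\qquad\|\xi_1\|_{L^2(B_4\setminus\Omega)}\to0 .
\end{equation}
Along the variation $U+t\xi$, the derivative of $F$ at $t=0$ is the uniformly bounded matrix
\[
 \dot F=T(U)\,\dd\xi(\bar E)+DT(U)[\xi]\,\dd U(\bar E).
\]
Let $W'$ denote the one-sided directional derivative of $W$. We use the minimality of $u$ and then replace $a$ by $a_r$, which costs $o(r^2)$ by Lemma~\ref{lem:weight}. This gives
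\begin{equation}\label{eq:first}
 \int\hat a\tr\dot F\,\dd\m+\int\hat a\,W'(F;\dot F)\,\dd\m\ge-o(r^2).
\end{equation}
On $\Omega$ we have $\dd\xi(\bar E)=(M-\zeta D\bar U)Z$, where
\begin{equation}\label{eq:M}
 M:=\big(\zeta D^2\psi+\varepsilon DV\big)+\chi''(h)\,(\nabla h-b)\otimes\nabla h .
\end{equation}
In particular, $\xi\to\nabla\bar\eta$ and $\dd\xi(\bar E)\to D^2\bar\eta$ in measure.

\smallskip\noindent\emph{Step 4: the trace term.}
We begin with the contribution of the target. By \eqref{eq:T},
\[
 \frac1{r^2}\int\hat a\big(\tr\dot F-\dd\xi_\alpha(\bar E_\alpha)\big)\dd\m\longrightarrow
 \int\Big(T_0(S_0x):D^2\bar\eta+DT_0(S_0x)[\nabla\bar\eta]:S_0\Big)\dd x .
\]
For fixed $i,j$ we have $\partial_i\partial_j(T_0)_{ij}=-k_{ij}/6$ and $\partial_j^2(T_0)_{ii}=k_{ij}/3$. After integration by parts, the limit equals
\[
 \Big(-\frac16-\frac13\Big)\sum_{i,j}k_{ij}\lambda_i\lambda_j\int\bar\eta\,\dd x .
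\]
For the contribution of the source, replace $\bar E$ by $E$ and integrate by parts on $X$. By \eqref{eq:divE}, \eqref{eq:small}, \eqref{eq:ahat} and \eqref{eq:xi},
\begin{align*}
 \int\hat a\,\dd\xi_\alpha(\bar E_\alpha)\,\dd\m
 &=-\int\xi_\alpha\big\langle\tfrac12\Theta+\nabla\hat a,\nabla z_\alpha\big\rangle\dd\m+o(r^2)\\
 &=-\int\big\langle\tfrac12\Theta+\nabla\hat a,\nabla(\eta\circ z)\big\rangle\dd\m
   -\varepsilon r\int\ell\cdot(V-\bar\zeta\bar b)\,\dd x+o(\varepsilon^2).
\end{align*}
Now use \eqref{eq:divTheta}, Lemma~\ref{lem:chart}(b), \eqref{eq:ahat} and $\eta\ge0$. They bound the first term of the last line above by $r^2\big(c-\frac12\Scal_w(x_0)\big)\int\bar\eta\,\dd x+o(r^2)$. Altogether,
\begin{equation}\label{eq:trace}
 \limsup\frac1{\varepsilon^2}\int\hat a\tr\dot F\,\dd\m\le\tau^2\Lambda\int\bar\eta\,\dd x-\tau\int\ell\cdot(V-\bar\zeta\bar b)\,\dd x .
\end{equation}

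\smallskip\noindent\emph{Step 5: the excess term.}
The set $B_4\setminus\Omega$ contributes $o(r^2)$. On $\Omega$ we have $\dot F=TMZ-\zeta F+O(r^2)$, where $T=T(U)$.

On $\Omega\setminus\Omega'$, homogeneity and subadditivity give
\[
 W'(F;\dot F)+\zeta W(F)\le W(TMZ)+Cr^2\le C\big(\varepsilon^2+|b|^2+|G-I|^2\big).
\]
For the second inequality, apply the two estimates in \eqref{eq:W2} to the two summands of \eqref{eq:M}. This is possible because $D^2\psi$ is positive definite, $\chi''\ge0$, and $\zeta$ is bounded below on the support of $V$. Since $b/\varepsilon$ converges strongly in $L^2$, the integral of the right side over $\Omega\setminus\Omega'$ is $o(\varepsilon^2)$.

On $\Omega'$, the gradient of $W$ at $F$ is $\varepsilon A$. Write
\[
 M=P+\varepsilon\big(DV-\varepsilon^{-1}b\otimes\nabla\zeta\big),\qquad P:=\zeta D^2\psi+\chi''(h)\nabla h\otimes\nabla h\ge0 .
\]
The matrices $P$ converge uniformly to $\bar\zeta S_0+D^2\bar\eta$, and $\|TMZ-M\|_{L^2}=o(r)$. By \eqref{eq:symA}, up to an error that tends to zero in $L^1(\Omega')$,
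\[
 \varepsilon^{-2}\big(W'(F;\dot F)+\zeta W(F)\big)=A:\big(DV-\varepsilon^{-1}b\otimes\nabla\zeta\big)-\tfrac12A^TA:P .
\]
The first term on the right pairs a weakly convergent sequence with a strongly convergent one. The integral of the second is upper semicontinuous, because $P\ge0$. Using \eqref{eq:defect}, we obtain
\begin{multline}\label{eq:excess}
 \limsup\frac1{\varepsilon^2}\int\hat a\,W'(F;\dot F)\,\dd\m\\
 \le\int\Big(\bar A:(DV-\bar b\otimes\nabla\bar\zeta)-\bar\zeta\,\bar A^T\bar A:S_0-\tfrac12D^2\bar\eta:\bar A^T\bar A\Big)\dd x-\int\bar\zeta\,\dd\mathfrak e .
\end{multline}

\smallskip\noindent\emph{Step 6: conclusion.}
By \eqref{eq:curl}, $\bar A^T\bar A:S_0=\bar A:D\bar b$. Put $\mathcal L(V):=\int(\bar A:DV-\tau\ell\cdot V)\,\dd x$. Then \eqref{eq:first}, \eqref{eq:trace} and \eqref{eq:excess} combine to give
\[
 \int\bar\zeta\,\dd\mathfrak e+\frac12\int D^2\bar\eta:\bar A^T\bar A\,\dd x\le\tau^2\Lambda\int\bar\eta\,\dd x+\mathcal L(V)-\mathcal L(\bar\zeta\bar b).
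\]
The limits in Step~2 do not depend on $V$. The linear functional $\mathcal L$ is thus bounded below on $C_c^\infty(D_1,\R^n)$, and so it vanishes there. It follows that $\bar A$ has constant divergence in $D_1$. It also follows that $\mathcal L(\bar\zeta\bar b)=0$, because $\bar\zeta\bar b\in W^{1,2}_0(D_1)$. Hence
\[
 \int\bar\zeta\,\dd\mathfrak e+\frac12\int D^2\bar\eta:\bar A^T\bar A\,\dd x\le\tau^2\Lambda\int\bar\eta\,\dd x .
\]
Both terms on the left are nonnegative, by Lemma~\ref{lem:linear}. If $\tau>0$, this proves \eqref{eq:Lambda}.

Suppose that $\tau=0$. Then $\mathfrak e=0$ in $D_1$, and $\bar A$ is constant there. For $O:=\exp(\varepsilon\bar A)$ we have
\[
 0\le\varepsilon^{-2}\big(\tn F-O:F\big)\le\varepsilon^{-2}W(F)-\bar A:F^{\mathrm a}/\varepsilon+\tfrac12\bar A^T\bar A:F+C\varepsilon .
\]
By \eqref{eq:curl} and \eqref{eq:defect}, the right side tends weakly to zero as a measure in $D_1$. Since $r=o(\varepsilon)$, we conclude that $\Exc(r/2)=o(\varepsilon^2)$. This contradicts \eqref{eq:doubling}, so $\tau>0$.
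\end{proof}

\section{Volume comparison, rigidity and stability}\label{sec:rigidity}

From now on, $\Ric_Y=-g_Y$. We record two properties of the target and a criterion for a map to be a covering. We then prove the main results.

\subsection{Two properties of the target}

\begin{lemma}[Nondegenerate targets]\label{lem:nondeg}
The form $Q_y$ is positive definite if $n\ge3$ and all sectional curvatures at $y$ are negative. It is also positive definite if $\tilde Y$ is a symmetric space without $\mathbb H^2$ factors.
\end{lemma}

\begin{proof}
If $Q_y(h)=0$, then $h_j=-h_i$ whenever $k_{ij}>0$. In the first case this forces $h=0$.

In the second case, suppose that $h\ne0$. Let $V_\pm$ be the eigenspaces for the eigenvalues $\pm\max_i|h_i|$. The matrix $(k_{ij})$ is doubly stochastic, so $\dim V_+=\dim V_-\ge1$. The space $V_+$ is abelian, hence contained in a maximal abelian subspace $\mathfrak a$. For each eigenvector $e_i\in V_+$, the Jacobi operator of $e_i$ is semidefinite, so its range lies in $V_-$. Thus $V_-$ contains the root space $\mathfrak p_\alpha$ of every root $\alpha$ that does not vanish on $V_+$.

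Consider an irreducible factor of rank $\mathsf r$ on which the projection of $V_+$ has dimension $m\ge1$. Let $L$ be the span of those of its roots that do not vanish on $V_+$. Reflections in the other roots preserve $L$, so every root lies in $L$ or in $L^\perp$. By irreducibility, $\dim L=\mathsf r$. If $m<\mathsf r$, the factor therefore contributes more than $m$ dimensions to $V_-$. If $m=\mathsf r$, it contributes all its root spaces. Their total dimension exceeds $\mathsf r$, since the factor is not $\mathbb H^2$. Summing over the factors gives $\dim V_->\dim V_+$, a contradiction.
\end{proof}

\begin{lemma}[Gain from taking barycenters]\label{lem:gain}
For every $\sigma\in(0,1)$ there is $\varrho>0$ with the following property. Let $y\in\tilde Y$, let $\nu$ be a probability measure on $\tilde Y$ with finite first moment, and put $\bar H:=\int H_y(q)\,\dd\nu(q)$. Then
\[
 n-\int\tn{\bar H^{-1}D_q\log_y}\,\dd\nu(q)\ge\frac{1-\sigma}2\int\min\{\dist^2(y,q),\varrho^2\}\,\dd\nu(q).
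\]
\end{lemma}

\begin{proof}
Write $L_q:=D_q\log_y$ and $t:=\dist(y,q)$. In terms of Hilbert--Schmidt norms,
\[
 2\tn{\bar H^{-1}L_q}\le|\bar H^{-1}|^2+|L_q|^2 .
\]
Since $\Ric_Y=-g_Y$, the expansions in normal coordinates read
\[
 |L_q|^2=n-\tfrac13t^2+O(t^3),\qquad\tr H_y(q)=n+\tfrac13t^2+O(t^3),\qquad\det L_q=1-\tfrac16t^2+O(t^3).
\]
Fix a small $\rho>0$ and put $N:=\int_{t\le\rho}(H_y(q)-I)\,\dd\nu$. Then $\bar H\ge I+N$ and $0\le N\le C\rho^2I$. Hence
\[
 n-|\bar H^{-1}|^2\ge\tfrac23(1-\sigma)\int_{t\le\rho}t^2\,\dd\nu .
\]
For $t\le\rho$ we also have $n-|L_q|^2\ge\frac13(1-\sigma)t^2$. The singular values of $L_q$ are at most $1$, and $\det L_q$ is nonincreasing along rays from $y$. So for $t>\rho$,
\[
 n-|L_q|^2\ge1-(\det L_q)^2\ge\rho^2/4 .
\]
The lemma follows with $\varrho=\rho/2$.
\end{proof}

\subsection{Recognition of coverings}

\begin{lemma}\label{lem:cover}
Let $u:X\to Y$ be a Lipschitz map such that $\dd u$ is an isometry almost everywhere. Assume that $u$ minimizes $\int|\dd v|^2\,\dd\m$ among the Lipschitz maps homotopic to it. Then $u$ is a Riemannian covering.
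\end{lemma}

\begin{proof}
The map $u$ is $1$-Lipschitz. For $\varphi\in C^\infty(Y)$, vary $u$ along Lipschitz multiples of $\nabla\varphi\circ u$. This gives
\[
 \Delta(\varphi\circ u)=\tr\Hess\varphi(\dd u,\dd u)=(\Delta_Y\varphi)\circ u .
\]
Hence $u$ pushes the heat kernel measure at $x$ forward to the heat kernel measure at $u(x)$. By Laplacian comparison, the second moment of $p_t(x,\cdot)\m$ is at most $2nt+o(t)$. The corresponding moment on $Y$ equals $2nt+o(t)$. Therefore, uniformly in $x$,
\[
 \int\Big(\dist^2(x,x')-\dist^2\big(u(x),u(x')\big)\Big)p_t(x,x')\,\dd\m(x')=o(t).
\]
The expression in parentheses is nonnegative, and it is $C\sqrt t$-Lipschitz on $B_{2\sqrt t}(x)$. By the lower bound in \eqref{eq:gauss}, it is $o(t)$ throughout $\overline B_{\sqrt t}(x)$. So $\dist(u(x),u(x'))/\dist(x,x')\to1$ uniformly as $\dist(x,x')\to0$. In particular, $u$ is locally injective and preserves lengths.

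It remains to show that $u$ is open. Let $\rho$ be small and let $\dist(y,u(x))<\rho/4$. The minimum of $\dist(u(\cdot),y)$ on $\overline B_\rho(x)$ is attained at some $x'\in B_\rho(x)$. Suppose that this minimum $\rho'$ is positive. Then $u$ maps a neighborhood of $x'$ into the complement of $B_{\rho'}(y)$, so the pushforward of $p_t(x',\cdot)\m$ gives this ball a mass tending to $0$ as $t\to0$. The heat kernel measure at $u(x')$ gives it a mass tending to $\frac12$, a contradiction. Thus $u$ is a length-preserving local homeomorphism between compact length spaces, and the lemma follows.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{(i) The inequality.}
The numbers $k_{ij}/n$ are nonnegative and add up to one, and $\sum_jk_{ij}=1$. The inequality of arithmetic and geometric means gives $\sum k_{ij}\lambda_i\lambda_j\ge n(\Jac u)^{2/n}$. So the map of Theorem~\ref{thm:schwarz} satisfies
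\[
 \Jac u\le\Big(\frac{\Scal_-+2c}n\Big)^{n/2}\qquad\m\text{-a.e.}
\]
Integrate this and let $c\to0$.

\medskip\noindent\emph{(ii) The equality case.}
If $f$ is homotopic to a Riemannian covering, then every map $v\simeq f$ lifts to a self-map of $X$ that is homotopic to the identity, and hence onto. Thus $\cV(f)=\m(X)$.

Conversely, assume that $\cV(f)=\m(X)$. Let $\mathcal E$ be the infimum of $\int\tn{\dd v}\,\dd\m$ over Lipschitz maps $v\simeq f$. Take $c_j\to0$, and let $a_j$ and $u_j$ be the weights and maps of Proposition~\ref{prop:exist}. Since $p_t\to1/\m(X)$ as $t\to\infty$, we have $a_j\ge1-o(1)$. As $a_j$ has mean one, $a_j\to1$ in $L^1$. Minimality then gives
\begin{equation}\label{eq:minseq}
 \int\tn{\dd u_j}\,\dd\m\longrightarrow\mathcal E .
\end{equation}

\smallskip\noindent\emph{Step 1: the singular values of $\dd u_j$ tend to $1$ in measure.}
We have $\Jac u_j\le1+o(1)$ and $\int\Jac u_j\,\dd\m\ge\m(X)$, so $\Jac u_j\to1$ in $L^1$.

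Let $N_j(y):=\#u_j^{-1}(y)$. By Moser's theorem, every smooth positive function of mean one on $Y$ is the Jacobian of a diffeomorphism isotopic to the identity. Composing $u_j$ with these diffeomorphisms shows that $N_j\ge\cV(f)/\Vol(Y)$ almost everywhere. Since $\int_YN_j\to\cV(f)$, the functions $N_j$ converge to this constant in $L^1$. Hence $(u_j)_*\m$ converges in total variation to a multiple of the volume of $Y$.

Einstein metrics are analytic \cite{DK}. The closed set where $Q_y$ is degenerate is therefore a null set, and it suffices to work on the preimage of a compact set where $Q_y$ is positive definite. Put $h_i:=\log\lambda_i$ and $\Upsilon(t):=e^t-1-t$. By \eqref{eq:schwarz},
\[
 0\le\sum_{i,l}k_{il}\Upsilon(h_i+h_l)=\sum_{i,l}k_{il}\lambda_i\lambda_l-n-2\log\Jac u_j\le2c_j-2\log\Jac u_j ,
\]
and the right side tends to zero in measure. The first sum is convex in $h$ and vanishes at $h=0$. By \eqref{eq:Q}, it is at least a fixed positive multiple of $|h|^2$ when $|h|\le1$. Hence $h\to0$ in measure. Together with \eqref{eq:minseq}, this yields
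\begin{equation}\label{eq:conc}
 \int\sum_i|\lambda_i(\dd u_j)-1|\,\dd\m\longrightarrow\mathcal E-n\m(X).
\end{equation}
In particular, $\mathcal E\ge n\m(X)$.

\smallskip\noindent\emph{Step 2: a limit map.}
By the Poincar\'e inequality, we may choose lifts of the $u_j$ for which $\log_o\circ\,u_j$ is bounded in $W^{1,1}_{\rm loc}(\tilde X)$, where $o\in\tilde Y$ is fixed. These lifts are equivariant for conjugates of $f_*$. Under these conjugates, each generator of $\pi_1(X)$ moves $o$ by a bounded amount, so only finitely many conjugates occur. After passing to a subsequence and applying one deck transformation, all the lifts are $f_*$-equivariant. By Rellich's theorem, a further subsequence converges almost everywhere to an equivariant map $u$.

\smallskip\noindent\emph{Step 3: $u$ is Sobolev and $\int|\dd u|^2\,\dd\m\le\mathcal E$.}
Fix $s\in(0,1]$ and apply Lemma~\ref{lem:smooth} to $u_j$. Let $\mathcal D_j(x)$ be the left side of the inequality in Lemma~\ref{lem:gain}, for $\nu=\nu_x$ and $y=(u_j)_s(x)$. For any linear contraction $L$, the polar decomposition of $\dd u_j$ gives
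\[
 \tn{L\circ\dd u_j}\le\tn L+\sum_i|\lambda_i-1| .
\]
Insert this in \eqref{eq:smooth}, integrate over $X$, and use \eqref{eq:conc}. Since $\kappa=1$, we find
\[
 \mathcal E\le\int\tn{\dd(u_j)_s}\,\dd\m\le e^s\Big(\mathcal E-\int_X\mathcal D_j\,\dd\m+o(1)\Big).
\]
Therefore
\begin{equation}\label{eq:Dj}
 \limsup_{j\to\infty}\int_X\mathcal D_j\,\dd\m\le s\,\mathcal E .
\end{equation}

Write $\Var_s(g):=\Ph_s|g|^2-|\Ph_sg|^2$. For $g\in L^2$, the spectral theorem shows that $\frac1{2s}\int\Var_s(g)\,\dd\m$ tends to $\int|\dd g|^2\,\dd\m$ as $s\to0$, and that the limit is infinite if $g\notin W^{1,2}$. Fix $\sigma$ and $\varrho$ as in Lemma~\ref{lem:gain}. Let $\Phi:\tilde Y\to\R^k$ be $1$-Lipschitz, with image of diameter at most $\varrho$. Then
\begin{equation}\label{eq:var}
 \Var_s(\Phi\circ u_j)(x)\le\int\big|\Phi(q)-\Phi\big((u_j)_s(x)\big)\big|^2\dd\nu_x(q)\le\frac2{1-\sigma}\mathcal D_j(x).
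\end{equation}
Letting $j\to\infty$, we get $\int_B\Var_s(\Phi\circ u)\,\dd\m\le C_Bs$ on every ball $B\subset\tilde X$. The same bound holds on all of $\tilde X$ after multiplying $\Phi\circ u$ by a Lipschitz cutoff. Indeed, near the support of the cutoff one uses
\[
 \Var_s(gg')\le2\|g\|_\infty^2\Var_s(g')+2\|g'\|_\infty^2\Var_s(g),
\]
and away from it one uses \eqref{eq:gauss}. By scaling, $\varphi\circ u\in W^{1,2}_{\rm loc}$ for every bounded Lipschitz function $\varphi$ on $\tilde Y$. By locality, $|\dd(\varphi\circ u)|\le\operatorname{Lip}(\varphi)|\dd u|$. Truncation and the Poincar\'e inequality then remove the boundedness assumption, so $u$ is Sobolev.

Now let $\Phi$ be the lift of an isometric immersion of $Y$ whose image has diameter at most $\varrho$. To obtain one, take a Nash embedding and wind each coordinate axis around a small circle. Then \eqref{eq:Dj} and \eqref{eq:var} give
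\[
 \frac1{2s}\int_X\Var_s(\Phi\circ u)\,\dd\m\le\frac{\mathcal E}{1-\sigma}.
\]
Let $s\to0$ and then $\sigma\to0$.

\smallskip\noindent\emph{Step 4: conclusion.}
Applying Lemma~\ref{lem:smooth} to $u$ and letting $s\to0$ gives $\mathcal E\le\int\tn{\dd u}\,\dd\m$. By Steps~1 and~3,
\[
 \int\sum_i\big(\lambda_i(\dd u)-1\big)^2\dd\m=\int|\dd u|^2\dd\m-2\int\tn{\dd u}\,\dd\m+n\m(X)\le n\m(X)-\mathcal E\le0 .
\]
So $\dd u$ is an isometry almost everywhere, and $\mathcal E=n\m(X)$. In particular, $u$ is Lipschitz and homotopic to $f$. Every Lipschitz map $v\simeq f$ satisfies
\[
 \int|\dd v|^2\dd\m\ge2\int\tn{\dd v}\,\dd\m-n\m(X)\ge n\m(X)=\int|\dd u|^2\dd\m .
\]
By Lemma~\ref{lem:cover}, $u$ is a Riemannian covering.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:stab}]
Suppose that $f_j:M_j\to Y$ are counterexamples with $\delta_j\to0$. By Theorem~\ref{thm:main}(i), $\Vol(M_j)\to d\Vol(Y)$. A subsequence therefore converges, inside a common compact metric space, to a noncollapsed $\RCD(-1,n)$ space $X$ with $\mathcal H^n(X)=d\Vol(Y)$ \cite{CC,DPG}. We construct a map $f:X\to Y$ with $\cV(f)\ge d\Vol(Y)$.

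First, there is $r_0>0$ such that each $f_j$ maps all loops of length at most $r_0$ to contractible loops. The argument is Anderson's \cite{Anderson}. The group $\pi_1(Y)$ is torsion-free, so a loop with noncontractible image has infinite order. Its powers would place $\lfloor1/r_0\rfloor$ fundamental domains inside a ball of radius $D+1$ in $\tilde M_j$. For small $r_0$, this contradicts Bishop's inequality.

Cover $X$ by finitely many ambient balls of radius $r_0/100$ centered in $X$, and let $P$ be the nerve of this cover. A partition of unity gives a Lipschitz map $\pi$ from a neighborhood of $X$ to $P$. For large $j$, define $F_j:P\to Y$ as follows. Send the vertices to the images under $f_j$ of points of $M_j$ near the centers, and send the edges to the images of minimizing segments. The boundary of each triangle becomes contractible by the choice of $r_0$. Since $Y$ is aspherical, $F_j$ extends to $P$. Subdividing loops shows that $F_j\circ\pi|_{M_j}$ and $f_j$ induce conjugate homomorphisms, so these maps are homotopic.

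The classes $\pi_*[M_j]\in H_n(P;\R)$ are integral. They form a bounded set, because the volumes of the $M_j$ are bounded. Along a subsequence they are thus all equal. Fix $j_0$ in this subsequence and put $f:=F_{j_0}\circ\pi$. Then $f|_{M_j}$ has degree $d$ for every $j$.

Let $v:X\to Y$ be Lipschitz and homotopic to $f|_X$. Embed $Y$ isometrically in $\R^k$, with nearest point projection $\Pi$. Extend $v$ to a Lipschitz map $\bar v$ from the ambient space to $\R^k$. The homotopy between $v$ and $f$ extends to a neighborhood of $X$. So for small $t$ and large $j$, the map $\Pi\circ\Ph^{M_j}_t\bar v$ is homotopic to $f|_{M_j}$, and the integral of its Jacobian is at least $d\Vol(Y)$. These maps are uniformly Lipschitz. By \ref{F:stab}, they converge strongly in $W^{1,2}$ to $\Pi\circ\Ph_tv$ as $j\to\infty$. Letting $t\to0$ afterwards gives $\int\Jac v\,\dd\m\ge d\Vol(Y)$.

Hence $\cV(f|_X)\ge\mathcal H^n(X)$. By Theorem~\ref{thm:main}, $X$ is a Riemannian covering of $Y$, and its volume shows that it has $d$ sheets. By \cite[Theorem~A.1.12]{CC}, $M_j$ is diffeomorphic to $X$ for large $j$. This is a contradiction.
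\end{proof}

\end{document}
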